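# Chiral edges cannot be gapped: the bulk–boundary obstruction for interacting fermions without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edge of a two-dimensional insulator or superconductor with nonzero Chern number cannot be gapped by any short-range interaction. No charge conservation, translation invariance or smallness is assumed. More generally, a gapped ground state of lattice fermions cannot have different Chern numbers in two cones. It follows that the full integer classification of free fermion phases in the plane survives interactions. Without symmetry, this was previously known modulo 48. We also prove that chiral free fermion phases contain no commuting projector model with local topological order. The proof combines the coarse boundary index with a scattering theory for the modular flow.

## 1. Introduction

Bunke and Ludewig [BL] attach to a spectral gap a coarse K-theory class on the boundary of a region. If the class is nonzero, no local boundary condition preserves the gap. For a half-plane, this obstruction is the Chern number; see also [KRS, LT, DZ].

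These are one-particle theorems. The physical prediction behind them is stronger: a chiral edge should stay gapless under arbitrary many-body interactions, even those that break every symmetry. This is not a formal consequence, because interactions do destroy other one-particle obstructions [FK].

The best previous results known to us are the following.

- With conserved charge, the Hall conductance obstructs gapped interfaces [KS] and commuting projector models [KF].
- Without symmetry, Kitaev [Ki, App. D] and Kapustin–Spodyneiko [KSp] gave arguments based on energy currents. These require assumptions on thermal states.
- Sopenko [S1] proved that the Chern number **modulo 48** is an invariant of interacting phases, for an equivalence relation a priori coarser than the one used here. His refined index for bosons [S2] conjecturally detects the full chiral central charge. A related nontriviality result for discretized conformal nets is announced in [JST].

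### Setting

Let $K=\bigoplus_{x\in\mathbb Z^2}\mathbb C^{m_x}$, with $m_x$ bounded. The CAR algebra $\mathcal A$ is generated by the self-adjoint fields $\gamma(f)=a(f)+a^*(f)$. They are real-linear in $f$ and satisfy $\{\gamma(f),\gamma(g)\}=2\operatorname{Re}\langle f,g\rangle$. For a set $S$ of sites, $K_S$, $1_S$ and $\mathcal A_S$ denote the corresponding subspace, projection and subalgebra. A *cone* is an open sector with apex $0$.

A bounded family $(a_x)$ in $\mathcal A$ is *almost local* if $\sup_x\operatorname{dist}(a_x,\mathcal A_{B_r(x)})=O(r^{-\infty})$. An *interaction* $H=\sum_xh_x$ is an almost local family of even self-adjoint elements. A *locally generated automorphism* is the time-one evolution of a time-dependent interaction.

All states are even. A ground state $\omega$ has a GNS vector $\Omega$, a parity operator $\Theta$ fixing $\Omega$, and a Hamiltonian $H_\omega\ge0$ annihilating $\Omega$. It is *gapped* if $0$ is a simple isolated eigenvalue of $H_\omega$. Gapped ground states are pure. Other ground states may exist.

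An operator $T$ on $K$ is *local* if $\|1_xT1_y\|=O(|x-y|^{-\infty})$. A *free insulator* is an invertible, local, real-linear, antisymmetric operator $\mathfrak h$, with dynamics $\gamma(f)\mapsto\gamma(e^{t\mathfrak h}f)$. This includes superconductors and disordered systems with a spectral gap. The operator $J=\mathfrak h|\mathfrak h|^{-1}$ is local, and the gapped ground state $\omega_J$ is annihilated by

$$c_J(f)=\tfrac12\big(\gamma(f)+i\gamma(Jf)\big).$$

Put $\mathfrak n_x=\sum_fc_J(f)^*c_J(f)$, where $f$ runs over a real orthonormal basis at $x$.

Let $\nu(J)$ be the Chern number of the projection $\frac12(1+iJ)$ on $K\otimes_{\mathbb R}\mathbb C$; see (2) below. A $p+ip$ superconductor has $\nu=\pm1$. For a charge-conserving insulator, $\nu$ is twice the usual Chern number.

**Definition.** A state $\omega$ *has Chern number $\nu$ in the cone $C$* if there are a free insulator with $\nu(J)=\nu$ and a locally generated automorphism $\alpha$ such that $\sum_{x\in C}\omega(\alpha(\mathfrak n_x))<\infty$.

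The automorphism allows an interacting bulk. Nothing is required outside $C$.

### Results

**Theorem A.** *If a gapped ground state of an interaction has Chern numbers $\nu_+$ and $\nu_-$ in two cones, then $\nu_+=\nu_-$.*

Say that $H$ *agrees with $\mathfrak h$ in $C$* if $\|i[H,\gamma(f)]-\gamma(\mathfrak hf)\|=O(|x|^{-\infty})$ for unit vectors $f$ at sites $x\in C$. The vacuum outside a sample is modelled by decoupled empty modes, and has $\nu=0$.

**Theorem B (no gapped edge).**

1. *Suppose $H$ agrees in two cones with free insulators of different Chern numbers. Then $0$ belongs to the essential spectrum of $H_\omega$ for every ground state $\omega$.*
2. *Restrict a finite-range free insulator with $\nu\ne0$ to the box $[-n,n]\times[0,n]$. Within a fixed distance of the boundary, add arbitrary interactions of uniformly bounded range and strength. Let $E_0^{(n)}\le E_1^{(n)}\le\cdots$ be the many-body eigenvalues. Then $E_j^{(n)}-E_0^{(n)}\to0$ as $n\to\infty$, for every $j$.*

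**Theorem C (the integer classification is stable).** *If $\omega_J$ and $\omega_{J'}$ are related by a locally generated automorphism, possibly after stacking with pure product states, then $\nu(J)=\nu(J')$. In particular, the $p+ip$ phase has infinite order under stacking.*

By [BTW], this covers differentiable paths of gapped interacting systems.

Commuting even projections $Q_x$ of bounded range have *local topological order*, with state $\omega$, if $\omega(Q_x)=1$ and the following holds for some $\kappa$ (cf. [BHM]). For all $x$, all $s\ge1$ and all $a\in\mathcal A_{B_s(x)}$,

$$QaQ=\omega(a)Q,\qquad Q=\prod_{|y-x|\le\kappa s}Q_y .$$

**Theorem D (no commuting projector model).** *Such a state cannot have a nonzero Chern number in any cone.*

Theorem C is new when $\nu(J)\equiv\nu(J')\pmod{48}$. Without symmetry, we know of no earlier proof of Theorem B or D for any $\nu\neq0$.

We do not obtain a rate in B(2), and B(1) does not exclude an infinitely degenerate eigenvalue $0$. We also do not define a chiral central charge for general gapped states.

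### Method

Cut the plane along two rays, one in each cone. If $\nu_+\ne\nu_-$, the cut can be redrawn so that all entangled modes along it move towards the origin under the modular flow (§3). We follow one such mode under the exact modular flow of the interacting state (§4). This gives a weakly null family of unit vectors whose excitations cannot escape in any direction. A gap forces every such family to have a convergent subsequence (§5), which is a contradiction.

The link between chirality and modular flow is suggested by [LH, KSKA]. Section 5 uses Hastings' factorization idea [Ha]. Strong stability of injective factors was used in connection with the split property by Matsui [Ma].

## 2. Preliminaries

### Locality

A time-dependent interaction generates automorphisms $\alpha_t$. They are pointwise limits of $\operatorname{Ad}u_r(t)$, where $\dot u_r=i\sum_{|x|\le r}h_x(t)\,u_r$. They preserve almost locality, with constants growing polynomially in $t$ [BTW, §2]. We use two standard consequences.

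- **(L1)** Suppose the terms of two generators differ by $O(|x|^{-\infty})$ in a cone. By Duhamel's formula, $\alpha(a_x)-\alpha'(a_x)=O(|x|^{-\infty})$ in every strictly smaller cone, for every almost local family $(a_x)$.
- **(L2)** For any set $S$, the interaction picture gives $\alpha_t=\alpha^S_t\circ\alpha'_t$. Here $\alpha^S$ is generated by the $h_x$ with $x\in S$, and $\alpha'$ by the $(\alpha_t^S)^{-1}(h_x)$ with $x\notin S$.

### Geometry and the index

Fix distinct rays $\ell_\pm$ from the origin. They divide the lattice into sectors $L$ and $R$, with $L$ swept counterclockwise from $\ell_+$. Put $\chi=1_L$. Choose a line through $0$ separating the rays, and let $\Lambda$ project onto the side containing $\ell_+$.

Let $\Gamma_j^\pm$ consist of the sites at angle less than $j\delta$ from $\ell_\pm$, and put $\Gamma_j=\Gamma_j^+\cup\Gamma_j^-$. Take $\delta$ so small that the sectors $\Gamma_8^\pm$ avoid the separating line.

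Write $T\equiv T'$ if $T-T'$ is Hilbert–Schmidt. If $T$ is local and $\operatorname{dist}(x,S')\ge c|x|$ for all large $x\in S$, then $1_ST1_{S'}\equiv0$.

Call a local operator *concentrated* if its entries also decay rapidly with the distance from the two rays. These operators form an ideal in the local operators, containing every $[T,\chi]$. A concentrated $T$ satisfies $T\equiv1_{\Gamma_1}T1_{\Gamma_1}$ and $[T,\Lambda]\equiv0$.

For self-adjoint $T$, put $\langle T\rangle=1_{(1/2,\infty)}(T)$. There is a bounded Borel function $\beta$ such that

$$\langle T\rangle-T=\beta(T)(T^2-T).\tag{1}$$

Likewise, $e^{2\pi iT}-1$ is a bounded function of $T$ times $T^2-T$.

For a local complex-linear projection $P$, put

$$A_P=P\chi P+P^\perp\chi P^\perp,\qquad u_P=e^{2\pi iP\chi P}=1+P(e^{2\pi iA_P}-1).$$

Then $0\le A_P\le1$, and $A_P-\chi$ is concentrated. Hence $[u_P,\Lambda]\equiv0$. The Chern number is

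$$\operatorname{Ch}(P)=\operatorname{ind}(\Lambda u_P\Lambda)=-\operatorname{ind}(\Lambda^\perp u_P\Lambda^\perp).\tag{2}$$

Neither index depends on the separating line. The first is unchanged when $\ell_-$ moves, and the second when $\ell_+$ moves. So $\operatorname{Ch}(P)$ does not depend on the rays. This boundary index equals the usual Chern number up to a sign convention [Ki, App. C], [FSSWY, Thm. 3.1].

### Reduction of Theorem A

Choose the rays and $\delta$ so that $\Gamma_8^\pm$ lie in the given cones. Join the two automorphisms in the definition by using the first generator on one side of the separating line and the second on the other side. Composition with a locally generated automorphism takes gapped ground states to gapped ground states. By (L1), we may therefore assume $\alpha=\mathrm{id}$ on $\Gamma_7$.

Next take two copies of the whole system, and identify $K\oplus K$ with $K\otimes_{\mathbb R}\mathbb C$. Then $J_\pm\oplus J_\pm=i(1-2P_\pm)$, where $P_\pm$ are local complex-linear projections with $\operatorname{Ch}(P_\pm)=\nu_\pm$. We call the new one-particle space $K$ again. Put

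$$P^\circ=\Lambda P_+\Lambda+\Lambda^\perp P_-\Lambda^\perp,\qquad P=\langle P^\circ\rangle,\qquad J=i(1-2P).$$

By (1), $P1_{\Gamma_7^\pm}\equiv P^\circ1_{\Gamma_7^\pm}\equiv P_\pm1_{\Gamma_7^\pm}$.

Define a real-linear isometry $V$ from $K$ to the GNS space $\mathcal H$ by $Vf=\gamma(f)\Omega$. Since $2c_J(f)\Omega=i(VJ-iV)f$, the hypothesis on the state becomes

$$(VJ-iV)1_{\Gamma_7}\equiv0.\tag{3}$$

This is the setting of §§3–5.

## 3. A cut with only incoming modes

Assume $\nu_+\ne\nu_-$. Put

$$A=\Lambda A_{P_+}\Lambda+\Lambda^\perp A_{P_-}\Lambda^\perp,\qquad U=e^{2\pi iA}.$$

Then $A-\chi$ is concentrated, $[A,P^\circ]\equiv0$, and $U-1\equiv1_{\Gamma_1}(U-1)1_{\Gamma_1}$. Consequently

$$[A,P]1_{\Gamma_3}\equiv0,\qquad[U,P]\equiv0,\tag{4}$$

and

$$PUP+P^\perp\equiv1+P^\circ(U-1)\equiv\Lambda u_{P_+}\Lambda+\Lambda^\perp u_{P_-}\Lambda^\perp .$$

By (2), $PUP$ has index $\nu_+-\nu_-$ on $PK$. Interchanging $L$ and $R$ replaces $U$ by $U^*$. We may thus assume that this index is a positive integer $\nu$.

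### Auxiliary modes

Let $Z=L^2(\mathbb R/\mathbb Z;\mathbb C^2\otimes\mathbb C^\nu)$. Let $\Pi$ project onto the Hardy space $Z_+$, spanned by the modes $e_y=e^{2\pi iys}$ with $y\ge0$. Write $T_u=\Pi u\Pi$, and let $\|\cdot\|_{-N}$ be the Sobolev norm of order $-N$. For smooth $u$ and every $N$,

$$\|[\Pi,u]z\|\le C_N\|z\|_{-N}.$$

On $I=(\frac14,\frac34)$ put

$$k(s)=-\tan2\pi s,\qquad n=\frac1{1+e^k},\qquad w=2\sqrt{n(1-n)}=\operatorname{sech}(k/2).$$

Extend $w$ by zero. Extend $n$ by $0$ on $[\frac18,\frac14]$ and by $1$ on $[\frac34,\frac78]$, and let it decrease smoothly from $1$ to $0$ on $[\frac78,\frac98]$. Both extensions are smooth. Define

$$\chi_0=\begin{pmatrix}1-n&w/2\\w/2&n\end{pmatrix},\quad \hat w=\begin{pmatrix}0&w\\w&0\end{pmatrix},\quad P_0=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad J_0=i(1-2P_0).$$

The matrix $\chi_0$ is a projection on $[\frac18,\frac78]$ and is diagonal outside $I$. Also $\chi_0+J_0\chi_0J_0=\hat w$. Let $Z_I\subset Z$ consist of the functions supported in $I$.

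Enlarge $K$ to $\hat K=K\oplus Z_+$, with $\hat P=P\oplus P_0$ and $\hat J=J\oplus J_0$. Place the spaces $e_y\otimes\mathbb C^{2\nu}$ at distinct sites of $\Gamma_1^+$.

**Proposition 1.** *There is a projection $\chi'$ on $\hat K$ such that:*

- *(a) $\chi'f=\chi f$ for $f$ supported outside $\Gamma_1$;*
- *(b) $\|\chi'\Pi z-\Pi\chi_0z\|\le C_N\|z\|_{-N}$ for all $z\in Z_I$ and all $N$;*
- *(c) $(\chi'+\hat J\chi'\hat J)1_{\Gamma_3}\equiv0\oplus T_{\hat w}$.*

*Proof.* Put $\hat A=A\oplus T_{\chi_0}$ and $\hat U=e^{2\pi i\hat A}\equiv U\oplus T_{\exp(2\pi i\chi_0)}$. The symbol $\exp(2\pi i\chi_0)$ is diagonal, and its first entry has winding number $1$. So its first Toeplitz block has index $-\nu$.

Thus $\hat U$ commutes with $\hat P$ modulo Hilbert–Schmidt operators, and both diagonal blocks have index zero. Polar decomposition of these blocks gives a unitary $U'\equiv\hat U$ commuting exactly with $\hat P$.

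Parametrize the unit circle by $e^{2\pi i\lambda}$, $0\le\lambda<1$. Consider the functions

$$\phi=\lambda(1-\lambda),\qquad\theta=\lambda-1_{\{\lambda>1/2\}}.$$

Both $\phi$ and $\lambda\phi$ are Lipschitz on the circle. Lipschitz functions of unitaries preserve $\equiv$. Hence

$$\phi(U')\equiv\hat A-\hat A^2,\qquad\hat A\,\phi(U')\equiv(\lambda\phi)(U').$$

Since $\theta$ is $\phi$ times a bounded Borel function, $\hat A\,\theta(U')\equiv(\lambda\theta)(U')$. Taking adjoints gives the same for $\theta(U')\hat A$. Therefore $X_0=\hat A-\theta(U')$ satisfies

$$X_0^2-X_0\equiv\big((\lambda-\theta)^2-(\lambda-\theta)\big)(U')=0.$$

Choose a smooth real function $\rho$ equal to $1$ on $[-\frac18,\frac18]$ and to $0$ on $I$. Put $F=1_{\Gamma_1}\oplus T_\rho$ on $K\oplus Z_+$. Then $F(\hat A-\hat A^2)\equiv\hat A-\hat A^2$, so $F\theta(U')F\equiv\theta(U')$. It follows that

$$X=(\chi\oplus T_{\chi_0})+F\Big(\big((A-\chi)\oplus0\big)-\theta(U')\Big)F$$

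satisfies $X\equiv X_0$. Define $\chi'=\langle X\rangle$. By (1), $\chi'\equiv X_0$.

Property (a) holds because $X$ equals $\chi$ on vectors supported outside $\Gamma_1$.

For $z\in Z_I$ we have $\rho z=0$, so $X\Pi z=\Pi\chi_0z+O(\|z\|_{-N})$. Apply this twice and use $\chi_0^2z=\chi_0z$. This gives $(X^2-X)\Pi z=O(\|z\|_{-N})$, and (b) follows from (1).

Finally, $\theta(U')$ commutes with $\hat J$. So $\chi'+\hat J\chi'\hat J=\hat J[\chi',\hat J]\equiv\hat J[\hat A,\hat J]$, and (c) follows from (4). ∎

Put the auxiliary modes in the product state with $P_0$ filled and $P_0^\perp$ empty. This is the gapped ground state of an on-site Hamiltonian, so the enlarged system satisfies all our assumptions. From now on we drop the hats on $K$, $P$ and $J$. The map $V_0=V\Pi:Z\to\mathcal H$ satisfies $V_0J_0=iV_0$ exactly.

## 4. Scattering for the modular flow

Call a bounded family of vectors $(\xi_t)$ *confined in $S$* if

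$$\lim_{r\to\infty}\ \limsup_{t\to\infty}\sum_{x\in S,\ |x|>r}\langle\xi_t,\mathfrak n_x\xi_t\rangle=0.$$

This says that no quasi-particles escape to infinity through $S$. On $\Gamma_7^\pm$, it does not matter whether $\mathfrak n_x$ is defined using $J$ or $J_\pm$.

**Proposition 2.** *Let $M$ be a parity-invariant von Neumann algebra on $\mathcal H$. Suppose that, for every $f\in K_{\Gamma_4}$, the field $\gamma(\chi'f)$ lies in $M$ and $\gamma(f-\chi'f)$ graded-commutes with $M$. Then there are unit vectors $\xi_t$, $t\ge0$, such that:*

- *(i) $\xi_t\to0$ weakly as $t\to\infty$;*
- *(ii) $\xi_t=a_t\Omega=b_t\Omega$ for uniformly bounded odd operators $a_t\in M$ and $b_t\in M'$;*
- *(iii) $(\xi_t)$ is confined in $\Gamma_3$.*

The gap is not used in this section. We first need an estimate.

**Lemma 3.** *Let $\mu\ge1$. Let $u\in Z_I$ be smooth and supported in $\{|k|\le\mu\}$, with $\|u^{(j)}\|_\infty\le C_j\mu^{2j}$ for all $j$. For $y,t,\tau\ge0$, not all zero,*

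$$\big\|e^{i(2\pi ys-tk+\tau n)}u\big\|_{-N}\le C_N'\,\mu^{2N}\,(y+t+\tau e^{-\mu})^{-N}.$$

*Proof.* We have $k'=-2\pi(1+k^2)$ and $n'=-k'n(1-n)$. On the support of $u$, the phase $\Phi=2\pi ys-tk+\tau n$ therefore satisfies

$$\Phi'\ge c(y+t+\tau e^{-\mu}),\qquad|\Phi^{(j)}|\le C_j\mu^{2(j-1)}\Phi'.$$

Pair with a test function in $H^N$ and integrate by parts $N$ times. ∎

*Proof of Proposition 2.*

**Step 1: the modular operator on linear fields.** Let $p$ be the real-orthogonal projection onto $\overline{M_{\rm sa}\Omega}$, and put $B=\frac12(p+ipi^{-1})$. This operator is complex-linear, and $0\le B\le1$.

Let $e\in M$ be the support projection of the vector state of $\Omega$. Let $\Delta$ and $\sigma_t$ be the modular operator and modular group of $eMe$, with $\Delta$ acting on $\mathcal H_0=\overline{eMe\Omega}$. We have

$$\overline{M_{\rm sa}\Omega}=\overline{(eMe)_{\rm sa}\Omega}\oplus\overline{(1-e)M\Omega}.$$

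So $B=1$ on $\overline{(1-e)M\Omega}$ and $B=0$ on $(M\Omega)^\perp$. On $\mathcal H_0$, the Rieffel–van Daele formula [RvD] gives $B=(1+\Delta)^{-1}$.

For $f\in K_{\Gamma_4}$ we claim that $pVf=V\chi'f$. Indeed, $V\chi'f\in M_{\rm sa}\Omega$. For $g=f-\chi'f$ and $a\in M_{\rm sa}$, we have $\operatorname{Re}\langle a\Omega,\gamma(g)\Omega\rangle=0$: use parity for the even part of $a$, and anticommutation for the odd part.

Combining this with Proposition 1(b) and $V_0J_0=iV_0$ gives

$$\|(BV_0-V_0B_0)z\|\le C_N\|z\|_{-N}\quad(z\in Z_I),\qquad B_0=\operatorname{diag}(1-n,\,n).\tag{5}$$

**Step 2: the wave operator.** Note that $e^{\tau J_0B_0}=e^{i\tau n}\operatorname{diag}(e^{-i\tau},1)$. We use Cook's method to define

$$Wz=\lim_{\tau\to\infty}e^{-i\tau B}V_0e^{\tau J_0B_0}z\qquad(z\in Z_I).$$

For smooth $z$ with compact support in $I$, the $\tau$-derivative is integrable by (5) and Lemma 3. The limit then exists on all of $Z_I$ by density.

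Lemma 3 also bounds the negative Fourier coefficients of $e^{i\tau n}z$, and shows that $(1-\Pi)e^{i\tau n}z\to0$. Thus $W$ is an isometry. It satisfies $WJ_0=iW$ and $WB_0=BW$. Since $0<n<1$ on $I$, its range lies in $\mathcal H_0$. Since $J_0\log(B_0^{-1}-1)=ik$, we obtain

$$\Delta^{it}W=We^{itk}.\tag{6}$$

Integrating the bound on the $\tau$-derivative gives, for $u$ as in Lemma 3, $N\ge2$ and $y+t>0$,

$$\|(W-V_0)(e_ye^{-itk}u)\|\le C_N\,\mu^{2N}e^\mu(y+t)^{1-N}.\tag{7}$$

We draw two conclusions. First, by density,

$$(W-V_0)e^{-itk}z\to0\quad\text{as }t\to+\infty,\qquad z\in Z_I.\tag{8}$$

Second,

$$(W-V_0)\hat w\ \text{ is Hilbert–Schmidt on }Z_+.\tag{9}$$

To prove (9), fix $v\in\mathbb C^{2\nu}$ and a smooth cutoff $\eta$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $y\ge2$, take $\mu=4\log y$ and $u=\eta(k/\mu)\hat wv$. Since $w\le2e^{-|k|/2}$, we have $\|\hat wv-u\|=O(1/y)$. Formula (7) with $N=7$ and $t=0$ gives $\|(W-V_0)e_yu\|=O(1/y)$. These bounds are square-summable in $y$.

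**Step 3: incoming fields.** For $z\in\chi_0Z_I$, put $\gamma_t(z)=\gamma(\chi'\Pi e^{-itk}z)\in M$. This operator has norm at most $\|z\|$. By Proposition 1(b), Lemma 3 and (8),

$$\gamma_t(z)\Omega-We^{-itk}z\to0\quad\text{as }t\to+\infty.\tag{10}$$

By (6), $\sigma_t(e\gamma_t(z)e)\Omega\to Wz$. A bounded family in $eMe$ that converges on $\Omega$ converges strongly, because $M'\Omega$ is dense in $e\mathcal H$. So the strong limit

$$\psi(z)=\lim_{t\to+\infty}\sigma_t\big(e\gamma_t(z)e\big)$$

exists. It is an odd self-adjoint element of $eMe$, with $\psi(z)\Omega=Wz$ and $\sigma_t(\psi(z))=\psi(e^{itk}z)$. Moreover,

$$\{\psi(z),\psi(z')\}\Omega=2\operatorname{Re}\langle z,z'\rangle\,\Omega.\tag{11}$$

Indeed, (10) shows that $(1-e)\gamma_t(z)\Omega\to0$, so the middle factor $e$ in each product can be dropped in the limit. It also shows that the scalar $\{\gamma_t(z),\gamma_t(z')\}$ tends to $2\operatorname{Re}\langle z,z'\rangle$.

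Fix a smooth unit vector $z_0\in\chi_0Z_I$ with compact support in $I$. Put

$$z_t=e^{itk}z_0,\qquad a_t=\psi(z_t),\qquad\xi_t=a_t\Omega=Wz_t.$$

The Riemann–Lebesgue lemma gives (i).

By (6), $a_0$ has compact spectrum for $\sigma$, so it is entire analytic. The standard modular inequality gives

$$\|ya_t\Omega\|\le\|\sigma_{i/2}(a_0)\|\,\|y\Omega\|\qquad(y\in M).$$

Define $b_t(y\Omega)=ya_t\Omega$, and set $b_t=0$ on $(M\Omega)^\perp$. These are uniformly bounded odd elements of $M'$. This proves (ii).

**Step 4: confinement.** For $f\in K_{\Gamma_4}$, commute $\gamma(\chi'f)$ past $b_t$ and anticommute $\gamma(f-\chi'f)$ past $a_t$. This gives

$$\gamma(f)\xi_t=(a_t+b_t)V\chi'f-a_tVf.$$

Consider real-linear maps of $f\in K_{\Gamma_3}$. Write $\approx$ for equality up to finitely many terms $Y_tS$, where $Y_t$ is uniformly bounded and $S$ is a fixed Hilbert–Schmidt operator. Let $\zeta$ be the $Z_+$-component of $f$. Using $J1_{\Gamma_3}\equiv1_{\Gamma_4}J1_{\Gamma_3}$, we get

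$$\begin{aligned}2c_J(f)\xi_t&\approx(a_t+b_t)(V\chi'+iV\chi'J)f-a_t(V+iVJ)f\\&\approx(a_t+b_t)V(\chi'+J\chi'J)f&&\text{by (3)}\\&\approx(a_t+b_t)V_0\hat w\zeta&&\text{by Proposition 1(c)}\\&\approx(a_t+b_t)W\hat w\zeta&&\text{by (9).}\end{aligned}$$

Put $\zeta_I=1_I\zeta$. Then $W\hat w\zeta=\psi(\chi_0\zeta_I)\Omega+i\psi(\chi_0J_0\zeta_I)\Omega$. Also $(a_t+b_t)\psi(z)\Omega=\{a_t,\psi(z)\}\Omega$. By (11),

$$(a_t+b_t)W\hat w\zeta=2\big(\operatorname{Re}\langle z_t,\zeta\rangle+i\operatorname{Re}\langle z_t,J_0\zeta\rangle\big)\Omega.$$

As a map of $\zeta\in Z_+$, this has Hilbert–Schmidt norm at most $4\|\Pi z_t\|$. That tends to zero, by Lemma 3 applied to $\bar z_0$.

Each error term satisfies $\sup_t\|Y_tS1_{\{|x|>r\}}\|_{\rm HS}\to0$ as $r\to\infty$. This proves (iii). ∎

**One-ray version.** Take $P_-=0$ in the construction, so that $A_{P_-}=\chi$. Then §§3–4 hold verbatim with $\Gamma_j^+$ in place of $\Gamma_j$. No assumption on the state near $\ell_-$ is needed.

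## 5. A gap implies compactness

For a closed subspace $E$ of a one-particle space, let $N(E)$ be the von Neumann algebra generated by the fields $\gamma(f)$, $f\in E$.

**Proposition 4.** *Let $\omega$ be a gapped ground state satisfying (3), and let $1\le j\le5$. Let $(\xi_n)$ be confined in $\Gamma_{j+2}$. For each of the sets $S=L\setminus\Gamma_j$ and $S=R\setminus\Gamma_j$, suppose that $\xi_n=y_n^S\Omega$, where the $y_n^S$ are uniformly bounded, odd, and anticommute with all fields in $S$. Then $(\xi_n)$ has a norm-convergent subsequence.*

*Proof.*

**Step 1: doubling.** Stack the system with its complex conjugate. On $\mathcal H\otimes\overline{\mathcal H}$ the fields are

$$\gamma(f\oplus g)=\gamma(f)\otimes1+\Theta\otimes\overline{\gamma(g)},\qquad f\oplus g\in\tilde K=K\oplus K.$$

The vector $\tilde\Omega=\Omega\otimes\bar\Omega$ defines a gapped ground state $\tilde\omega$, so this representation is irreducible. Condition (3) holds for $\tilde J=J\oplus(-J)$, which corresponds to $\tilde P=P\oplus P^\perp$.

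The self-adjoint unitary

$$\Sigma=\begin{pmatrix}P&P^\perp\\P^\perp&P\end{pmatrix}$$

satisfies $\tilde P=\Sigma(1\oplus0)\Sigma$. Hence the projection $D_0=\Sigma1_{\Gamma_{j+1}}\Sigma$ commutes with $\tilde P$. Replacing $P$ by the local operator $P^\circ$ shows that

$$D_01_{\Gamma_j}\equiv1_{\Gamma_j},\qquad D_0\equiv1_{\Gamma_{j+2}}D_01_{\Gamma_{j+2}},\qquad1_{L\setminus\Gamma_j}D_01_{R\setminus\Gamma_j}\equiv0.$$

Compress $D_0$ to the left and right parts of $\Gamma_{j+2}\setminus\Gamma_j$, and round both compressions using (1). This gives a projection

$$D=1_{\Gamma_j}\oplus D_L\oplus D_R\equiv D_0.$$

Identify projections with their ranges. Then

$$\tilde K=E_L\oplus D\oplus E_R,\qquad E_L\subset\tilde K_{L\setminus\Gamma_j},\quad E_R\subset\tilde K_{R\setminus\Gamma_j}.$$

**Step 2: the middle algebra is of type I.** On $D$ put $J_D=i(1-2\langle D\tilde PD\rangle)$. Then $J_DD\equiv\tilde JD$. Let $(f_l)$ be an orthonormal basis of $D$ for the complex structure $J_D$, and put $c_l=c_{J_D}(f_l)$. By (3), $\sum_l\|c_l\tilde\Omega\|^2<\infty$.

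The increasing even projections $e_m^D=\prod_{l>m}(1-c_l^*c_l)$ satisfy

$$\|(1-e_m^D)\xi\|^2\le\sum_{l>m}\|c_l\xi\|^2.\tag{12}$$

Their supremum is nonzero and commutes with all fields, so it is $1$. Thus the fields in $D$ act in a multiple of the Fock representation. In particular, $N(D)$ is a type I factor containing its own parity operator $\Theta_D$, and $e_m^DN(D)e_m^D$ is finite-dimensional.

**Step 3: factorization of the dynamics.** Put $X=L\cup\Gamma_j$ and $Y=R\cup\Gamma_j$. Let $\mathcal B$ be the $C^*$-algebra generated by $N(\tilde K_X)$ and $N(\tilde K_Y)$. It contains the doubled CAR algebra $\tilde{\mathcal A}$. We claim that the GNS Hamiltonian $\tilde H$ satisfies

$$e^{it\tilde H}\in\mathcal B\qquad(t\in\mathbb R).\tag{13}$$

By the gap, there is a real Schwartz function $\varphi$ of integral $1$ with

$$\int\varphi(t)e^{it\tilde H}dt=|\tilde\Omega\rangle\langle\tilde\Omega|.\tag{14}$$

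Let $\tau_t$ be the doubled dynamics. Replace each term $h_x$ of its interaction by $\int\varphi(t)\tau_t(h_x)\,dt-\tilde\omega(h_x)$. The new terms are almost local, generate the same dynamics, and annihilate $\tilde\Omega$.

Apply (L2) with $S=L$. It factors $\tau_t$ into two evolutions, with terms indexed by $L$ and by $R$ respectively. All these terms annihilate $\tilde\Omega$.

Consider the first evolution, with terms $g_x(t)$. Its finite propagators $u_r(t)$ fix $\tilde\Omega$. They therefore converge strongly to the unitary $u(t)$ that implements this evolution and fixes $\tilde\Omega$.

Let $g_x'$ be the tracial conditional expectation of $g_x$ onto $\tilde{\mathcal A}_X$. For $x\in L$ we have $\operatorname{dist}(x,X^c)\ge c|x|$. So $\sum_x\|g_x-g_x'\|$ converges, uniformly for bounded $t$. Let $u_r'$ be the finite propagators of the $g_x'$. The generator of $u_r'^*u_r$ is

$$u_r'^*\sum_{|x|\le r}(g_x-g_x')\,u_r',$$

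which converges in norm. Hence $u_r'^*u_r$ converges in norm to a unitary in $\tilde{\mathcal A}$, and $u_r'$ converges strongly to an element of $N(\tilde K_X)$. Thus $u(t)\in\mathcal B$.

The same argument applies to the second evolution, with $Y$ in place of $X$. The product of the two unitaries implements $\tau_t$ and fixes $\tilde\Omega$, so it is $e^{it\tilde H}$. This proves (13).

**Step 4: the outer algebras are of type I.** Put $N=N(E_L)$. An even central element of $N$ commutes with every field and is therefore scalar. A $\mathbb Z_2$-graded $C^*$-algebra with even part $\mathbb C$ has dimension at most two. So $N$ is either a factor or a sum of two factors exchanged by parity. It is injective, since it is generated by an increasing sequence of matrix algebras.

A bounded sequence $(v_n)$ in a von Neumann algebra is *centralizing* if $\|v_n\phi-\phi v_n\|\to0$ for every normal functional $\phi$. We use two standard theorems [C1, C2, Hg, Ta].

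- A centralizing sequence asymptotically commutes, in the strong topology, with every element of the algebra.
- An injective factor with separable predual that is not of type I is isomorphic to its tensor product with the hyperfinite $\mathrm{II}_1$ factor.

Let $(v_n)$ be an even centralizing sequence in $N$. Multiplying the odd elements of $N$ by $\Theta_D$ identifies $N(E_L\oplus D)$ with $N\,\bar\otimes\,N(D)$. Under this identification $v_n$ becomes $v_n\otimes1$, which is again centralizing.

Since $\tilde K_X\subset E_L\oplus D$, the sequence asymptotically commutes with $N(\tilde K_X)$. Since $\tilde K_Y\perp E_L$, it commutes exactly with $N(\tilde K_Y)$. It therefore asymptotically commutes with $\mathcal B$. By (13), for every $t$,

$$\langle v_n\tilde\Omega,e^{it\tilde H}v_n\tilde\Omega\rangle-\|v_n\tilde\Omega\|^2\to0.$$

Integrate against $\varphi$ and use (14). With $\lambda_n=\langle\tilde\Omega,v_n\tilde\Omega\rangle$, this gives $(v_n-\lambda_n)\tilde\Omega\to0$. Asymptotic commutation with $\tilde{\mathcal A}$ then gives $v_n-\lambda_n\to0$ strongly. The same holds for the adjoints.

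Now take the algebra of all centralizing sequences in $N$, modulo those tending to zero $*$-strongly along a fixed free ultrafilter. It is a graded $C^*$-algebra with even part $\mathbb C$, so it has dimension at most two. If $N$ were not of type I, its hyperfinite $\mathrm{II}_1$ tensor factor would supply a copy of $M_2(\mathbb C)$ in this algebra. Hence $N(E_L)$ is of type I, and so is $N(E_R)$.

**Step 5: compactness.** Choose even projections $e_m^L\uparrow1$ in $N(E_L)$ and $e_m^R\uparrow1$ in $N(E_R)$ whose corners are finite-dimensional. Put $e_m=e_m^Le_m^De_m^R$. The space $e_m\tilde{\mathcal A}e_m$ lies in the span of products of the three finite-dimensional corners. By irreducibility, $e_m$ has finite rank.

Put $\tilde\xi_n=\xi_n\otimes\bar\Omega$. The operator $y_n^{L\setminus\Gamma_j}\otimes1$ anticommutes with the fields in $E_L$, so it commutes with $e_m^L$. Hence

$$\sup_n\|(1-e_m^L)\tilde\xi_n\|\le C\|(1-e_m^L)\tilde\Omega\|\to0.$$

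The same holds for $e_m^R$.

Define $G_nf=c_{\tilde J}(f)\tilde\xi_n$ on $\tilde K_{\Gamma_{j+2}}$. Confinement in the first layer and (3) in the second give

$$\lim_r\limsup_n\|G_n1_{\{|x|>r\}}\|_{\rm HS}=0.$$

The $G_n$ are uniformly bounded, $1_{\{|x|\le r\}}$ has finite rank, and $J_DD\equiv\tilde JD$. It follows that $\lim_m\limsup_n\sum_{l>m}\|c_l\tilde\xi_n\|^2=0$.

Together with (12), these estimates give $\lim_m\limsup_n\|(1-e_m)\tilde\xi_n\|=0$. So $(\tilde\xi_n)$ is precompact, and so is $(\xi_n)$. ∎

## 6. Proofs of the theorems

### Theorem A

Suppose $\nu_+\ne\nu_-$. Apply Proposition 2 to $M=N(\chi'K)$. We have $\xi_t=a_t\Omega=b_t\Theta\Omega$. By Proposition 1(a), $a_t$ anticommutes with the fields in $R\setminus\Gamma_1$, and $b_t\Theta$ anticommutes with those in $L\setminus\Gamma_1$.

Proposition 4 with $j=1$ now gives a norm-convergent subsequence of $(\xi_n)_{n\in\mathbb N}$. This is impossible for weakly null unit vectors. ∎

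### Theorem B

First suppose that $H$ agrees with $\mathfrak h$ in a cone. We show that every ground state has Chern number $\nu(J)$ in each strictly smaller cone.

The operators $e^{t\mathfrak h}$ are local, with constants polynomial in $t$. Let $f$ be a unit vector at a site $x$ of the smaller cone. Duhamel's formula gives, for every $N$ and some $N'$,

$$\|\tau_t(\gamma(f))-\gamma(e^{t\mathfrak h}f)\|\le C_N(1+|t|)^{N'}|x|^{-N}.$$

Choose a Schwartz function $\varphi$ such that $\int\varphi(t)e^{it\lambda}dt$ vanishes for $\lambda\ge0$ and equals $1$ on the negative spectrum of the complexified operator $-i\mathfrak h$. Then

$$\int\varphi(t)\tau_t(\gamma(f))\Omega\,dt=0,\qquad\int\varphi(t)\gamma(e^{t\mathfrak h}f)\,dt=c_J(f).$$

Hence $\omega(\mathfrak n_x)=O(|x|^{-\infty})$, as required. By Theorem A, an interaction as in B(1) has no gapped ground state.

*Proof of (1).* Suppose that $0$ is an isolated eigenvalue of $H_\omega$ of finite multiplicity. The commutant of $\mathcal A$ commutes with $H_\omega$ [BR, Prop. 5.3.19]. It embeds in $\ker H_\omega$ through $b\mapsto b\Omega$, so it is finite-dimensional.

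Restrict to a minimal subspace invariant under $\mathcal A$ and $\Theta$. This subspace contains a zero-energy vector. On it, the commutant is either $\mathbb C$ or $\mathbb C+\mathbb Cu$, with $u$ an odd self-adjoint unitary.

Take two copies of this representation. In the first case the result is irreducible. In the second, its commutant is graded by the two parities with scalar degree-zero part, so it has dimension at most four. It is therefore the copy of $M_2(\mathbb C)$ generated by the anticommuting odd unitaries $u\otimes\Theta$ and $1\otimes u$. Restrict to the range of an even minimal projection in it.

In both cases we obtain an irreducible representation of the two-copy system that has a parity operator. Its lowest energy is an isolated eigenvalue of finite multiplicity. Choose a ground vector $\Omega'$ of definite parity.

By Kaplansky's density theorem, there is an even local self-adjoint $v$ whose compression to the ground space is close to $-|\Omega'\rangle\langle\Omega'|$. Adding $\varepsilon v$, for small $\varepsilon>0$, makes the lowest eigenvalue simple and isolated. The perturbed interaction thus has a gapped ground state. It still agrees in two cones with insulators of different Chern numbers, which is a contradiction.

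*Proof of (2).* Suppose $E_j^{(n)}-E_0^{(n)}\ge g>0$ along a subsequence. Choose ground vectors of definite parity. Along a further subsequence, the local terms converge to a half-plane interaction $H$, and the states converge to a ground state $\omega$ of $H$.

For local $a$, both $\omega_n(a^*a)$ and $\omega_n(a^*[H_n,a])$ converge to the corresponding quantities for $\omega$ and $H$. Local vectors form a core for $H_\omega$. By the min–max principle, the spectral projection of $H_\omega$ for $[0,g)$ has rank at most $j$. Filling the other half-plane with decoupled empty modes contradicts (1). ∎

### Theorem C

On-site even unitaries turn any even pure product state into an occupation-number state, which is free with $\nu=0$. We may therefore absorb the stacked states into $J$ and $J'$.

If $\omega_J\circ\alpha=\omega_{J'}$, then the gapped state $\omega_J$ has both Chern numbers $\nu(J)$ and $\nu(J')$ in every cone. They are equal by Theorem A. The last assertion follows because $\nu$ is additive under stacking. ∎

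### Theorem D

By local topological order, $\omega$ is the only state with $\omega(Q_x)=1$ for all $x$. It is therefore pure, and it is a gapped ground state of $\sum_x(1-Q_x)$.

Suppose it has a nonzero Chern number in a cone, with automorphism $\alpha$. Choose both sectors $\Gamma_8^\pm$ inside that cone, and pass to two copies as in §2.

We first replace $\alpha$ by an automorphism with small angular spread. Divide the plane into narrow sectors, coloured alternately black and white. Use (L2) to factor $\alpha$ into an evolution indexed by the black sectors and one indexed by the white sectors. Replace each term by its conditional expectation onto a slightly wider sector, keeping the wider sectors of each colour disjoint.

The terms change by $O(|x|^{-\infty})$. By (L1), the resulting automorphism $\beta$ can be used in place of $\alpha$. If the sectors are narrow enough, then for large $|x|$ the projection $Q_x'=\beta^{-1}(Q_x)$ is supported at angle less than $\delta/3$ from $x$.

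Work with the gapped state $\omega\circ\beta$, which satisfies (3). Apply the one-ray version of §3 at $\ell_+$. Let $\ell'$ be the boundary ray of $\Gamma_4^+$ lying in $L$. Let $M$ be generated by

- the fields $\gamma(\chi'f)$ with $f\in K_{\Gamma_4^+}$;
- the projections $Q_x'$ with $|x|$ large and $x$ at angle at most $\delta/3$ from $\ell'$.

Then $M\subset N(K_{\Gamma_5^+})$, and the one-ray version of Proposition 2 applies. It gives weakly null unit vectors $\xi_t=a_t\Omega=b_t\Omega$ that are confined in $\Gamma_3^+$.

Let $x\notin\Gamma_2^+$ be large. There are three cases. The projection $Q_x'$ is a generator of $M$, or it is supported in $(L\cap\Gamma_4^+)\setminus\Gamma_1^+$, or its support avoids $(L\cap\Gamma_4^+)\cup\Gamma_1^+$. In the first two cases $Q_x'\in M$. In the third, $Q_x'\in M'$, because the projections commute with one another. So $Q_x'$ commutes with $b_t$ or with $a_t$, and

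$$Q_x'\xi_t=\xi_t.$$

Now let $x\in\Gamma_7\setminus\Gamma_3^+$ be large. Approximate $\beta(\mathfrak n_x)$ within $O(|x|^{-\infty})$ by an element supported in the ball of radius $|x|^{1/2}$ about $x$. The vector $\xi_t$ is fixed by every $Q_y'$ with $|y-x|\le\kappa|x|^{1/2}$. Local topological order gives, uniformly in $t$,

$$\langle\xi_t,\mathfrak n_x\xi_t\rangle=\omega(\beta(\mathfrak n_x))+O(|x|^{-\infty}).$$

The right side is summable, so $(\xi_t)$ is confined in all of $\Gamma_7$. The operators $a_t$ anticommute with every field outside $\Gamma_5$. Proposition 4 with $j=5$ gives a convergent subsequence, which is a contradiction. ∎
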